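\documentclass[reqno,a4paper]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{enumerate}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\title[Viscous vortices of both signs]{Uniform in time mean field limit for viscous vortices of both signs in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N$ point vortices in $\R^2$, driven by independent Brownian motions, with circulations of arbitrary signs and at arbitrary Reynolds number. For every finite measure as initial vorticity, we prove that the empirical vorticity converges to the solution of the Navier--Stokes equation at the diffusive length scale, uniformly for $t\in[0,+\infty)$. For smooth data with Gaussian decay, the relative entropy of the law of the vortices with respect to the tensorized limit is bounded independently of $N$ and $t$. This gives the optimal rate $N^{-1/2}$ for all times. In the plane, and without smallness conditions, such a bound was known for equal circulations.
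\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the long time accuracy of the random vortex approximation of a viscous planar fluid. The vortices solve
\begin{equation}\label{sde}
dx_i=\frac1N\sum_{j\ne i}\gamma_jK(x_i-x_j)\,dt+\sqrt2\,dB_i,\qquad K(x)=\frac{x^\perp}{2\pi|x|^2},
\end{equation}
where $B_1,\dots,B_N$ are independent Brownian motions in $\R^2$ and the circulations $\gamma_i$ belong to $[-\Gamma,\Gamma]$. The measure $\omega^N(t)=N^{-1}\sum_i\gamma_i\delta_{x_i(t)}$ is expected to approach the solution of the Navier--Stokes equation in vorticity form,
\begin{equation}\label{ns}
\left\{\begin{array}{l}
D_t\omega+u\cdot\nabla\omega=\Delta\omega,\quad u=K*\omega,\qquad t>0,\ x\in\R^2,\\[1mm]
\omega(0)=\omega_0 .
\end{array}\right.
\end{equation}
The viscosity is normalized to $1$, so that $\Gamma$ plays the role of the Reynolds number. It is never assumed to be small.

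The approximation goes back to Chorin \cite{Ch}. On bounded time intervals, convergence was proved with a cutoff in the kernel in \cite{MP}, and in \cite{Me} for measures with small atomic part. Without cutoff it was proved in \cite{Os2} for large viscosity, and in \cite{FHM} for every viscosity and data of finite entropy. Jabin and Wang \cite{JW} obtained the rate $N^{-1/2}$ on the torus, by estimating the relative entropy $H$ of the law of the $N$ vortices with respect to the tensorized limit. Their estimate was made uniform in time in \cite{GLM}.

The plane is more delicate, since the solution spreads and never becomes flat at its own scale. Feng and Wang \cite{FW1,FW2} bounded $H$ independently of $N$, also for circulations of both signs, with a bound that grows with $t$. For \emph{equal} circulations, uniform bounds are due to Monmarch\'e, Ren and Wang \cite{MRW}; see also Rosenzweig and Serfaty \cite{RS}. As far as we know, it has remained open whether the approximation is uniform in time for general circulations. We show that it is.

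The natural variables are
\begin{equation}\label{ssv}
\xi=\frac{x}{\sqrt{1+t}},\qquad \tau=\log(1+t).
\end{equation}
Let $w^N(\tau)$ and $w(\tau)$ be the images of the measures $\omega^N(t)$ and $\omega(t)$ under $x\mapsto\xi$. In Section 3 we allow any finite measure $\omega_0$, with atoms of any size, and we prove that for every $\eps>0$
\begin{equation}\label{introA}
\sup_{\tau\ge0}\ \PP\big(\|w^N(\tau)-w(\tau)\|_*>\eps\big)\le Ce^{-cN},
\end{equation}
where $\|\cdot\|_*$ is the norm dual to $C^1_b(\R^2)$ (Theorem \ref{thmA}). In Section 4 we take independent initial data, with regularity assumptions of the kind used in \cite{FW1,FW2}, and we prove that
\begin{equation}\label{introB}
\sup_{N\in\N}\ \sup_{\tau\ge0}H(\tau)<+\infty
\end{equation}
(Theorem \ref{thmB}). It follows that, at all times, the error in a smooth observable has size $O(N^{-1/2})$ and mean $O(N^{-1})$.

Our method comes from the work of Angiuli and Lunardi \cite{AL} on semilinear nonautonomous equations with unbounded coefficients. They differentiate the norm of a solution in a space $L^{p(t)}(\mu_t)$, where $\{\mu_t\}$ is an evolution system of measures for the linear part. The drift disappears from the derivative, and a logarithmic Sobolev inequality handles the remaining entropy term, as in Gross' theorem \cite{Gr}. This computation is insensitive to the dimension, and we use it twice in $\R^{2N}$. In Section 2 the reference measure is the Lebesgue measure and $p(t)$ runs from $1$ to $+\infty$. We obtain a Gaussian bound for \eqref{sde} whose constants tensorize, which is the basis of \eqref{introA}. In Section 4 we use the limiting case $p\to1$, with the tensor powers of an evolution system of measures for
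\begin{equation}\label{oper}
\A(\tau)=\Delta+\Big(v(\tau,\xi)-\frac\xi2\Big)\cdot\nabla,\qquad v=K*w .
\end{equation}

For equal circulations the second computation can be closed directly, as in \cite{MRW,RS}. In general it cannot. Even at the Gaussian equilibrium, the entropy production contains a quadratic form with kernel proportional to
$$(\gamma'-\gamma)\,\xi\cdot K(\xi-\xi'),$$
which has size $\Gamma$ and does not decay in time. We use \eqref{introA} to bound this term by a small multiple of $H$, plus the variance of smooth observables of the vorticity. That variance is then controlled by the linearized stability of the Lamb--Oseen vortex \cite{GW}. For regular interactions on the torus, the use of linearized stability to get time uniform weak error bounds is due to Delarue and Tse \cite{DT}.

The constants in \eqref{introA} and \eqref{introB} come from a compactness argument and are not explicit. Examples of admissible data are in Remark \ref{examples}. The Appendix contains the proofs of the linear parabolic estimates used in Section 4.

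\subsection*{Notations}
We set $x^\perp=(-x_2,x_1)$, $G_t(x)=(4\pi t)^{-1}e^{-|x|^2/4t}$, $G=G_1$ and $q(\xi)=1+|\xi|^2$. The norm of $L^p$ with respect to the Lebesgue measure is $\|\cdot\|_p$. For $k\ge0$, $C^k_b$ is the usual space of functions with bounded derivatives, or the corresponding H\"older space if $k$ is not an integer. Matrices have the Frobenius norm and the scalar product $M:M'$.

For a finite measure $m$ we write $\langle m,\psi\rangle=\int\psi\,dm$ and
$$\|m\|_*=\sup\{\langle m,\psi\rangle:\ \|\psi\|_\infty+\|\nabla\psi\|_\infty\le1\}.$$
Vague and narrow convergence refer to test functions in $C_0$ and in $C_b$, respectively. We set $S=[-\Gamma,\Gamma]\times\R^2$, $X=(x_1,\dots,x_N)$ and $\mu^N=N^{-1}\sum_i\delta_{x_i}$.

The letters $C$, $c$ denote positive constants that do not depend on $N$, on time, or on the radius $r$ introduced below. A family of events is \emph{negligible} if their probabilities are at most $Ce^{-cN}$.

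\section{Assumptions and preliminary estimates}

The initial data $(\gamma_i,x_i(0))\in S$ may be random and may depend on $N$. They are independent of the Brownian motions.

\begin{hyp}\label{base}
There is a probability measure $\rho_0$ on $S$ such that, for every $\Phi\in C_b(S)$ and $\eps>0$, the events
$$\Big|\frac1N\sum_{i=1}^N\Phi(\gamma_i,x_i(0))-\langle\rho_0,\Phi\rangle\Big|>\eps$$
are negligible.
\end{hyp}

This holds for deterministic data whose empirical measures converge to $\rho_0$. By Hoeffding's inequality, it also holds for independent samples of $\rho_0$. We set $\omega_0=\int\gamma\,\rho_0(d\gamma,\cdot)$ and $\alpha=\omega_0(\R^2)$. Every measure of total variation at most $\Gamma$ is obtained in this way.

We need the following known facts about \eqref{ns}.

\begin{thm}\label{known}
\begin{enumerate}[\rm(i)]
\item {\rm(\cite{GG} and the references therein.)} For every finite measure $\omega_0$, problem \eqref{ns} has a solution $\omega\in C((0,+\infty);L^1\cap L^\infty)$, which is smooth for $t>0$ and tends narrowly to $\omega_0$ as $t\to0$. Its $L^p$ norms do not increase, and $\|\omega(t)\|_\infty\le C/t$. For every $T>0$, it is the only mild solution in $C((0,T);L^1\cap L^\infty)$ that is bounded in $L^1$ and tends vaguely to $\omega_0$.
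\item {\rm(\cite{GW})} We have $\|w(\tau)-\alpha G\|_1\to0$ as $\tau\to+\infty$. If $q^{3/2}\omega_0\in L^2$, then $\|q^{3/2}(w(\tau)-\alpha G)\|_2\le Ce^{-c\tau}$.
\end{enumerate}
\end{thm}

Fix a smooth function $\chi:[0,+\infty)\to[0,1]$ that vanishes near $0$ and equals $1$ on $[1,+\infty)$. Set $K_r(x)=\chi(|x|/r)K(x)$ and $K_0=K$. Our theorems concern \eqref{sde} with the kernel $K_r$, for any $r\in[0,1/N]$.

If $r=0$, we assume that the initial positions are distinct. Then the vortices never collide, by \cite{Os1}. Hence, for fixed $N$ and $t$, the law of the regularized system converges in total variation to that of \eqref{sde} as $r\to0$. All our bounds are stable under this limit, because relative entropy is lower semicontinuous. \emph{So we assume $0<r\le1/N$ in the proofs.}

The drift $b=(b_1,\dots,b_N)$, $b_i(X)=N^{-1}\sum_j\gamma_jK_r(x_i-x_j)$, is then bounded with all its derivatives, and $\dv_{x_i}b_i=0$. As in \cite{Os3,JW}, we write the kernel as the divergence of a bounded matrix:
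\begin{equation}\label{V}
(K_r)_k=\sum_{l=1}^2D_l(V_r)_{kl},\qquad V_r(x)=\frac{x^\perp\otimes x}{2\pi|x|^3}\int_0^{|x|}\chi(s/r)\,ds .
\end{equation}
The field $V_r$ vanishes near $0$, and it satisfies $|V_r|\le1$ and $|D^nV_r(x)|\le C_n|x|^{-n}$. For $\delta\in(0,1)$ we set $V'=\chi(|\cdot|/\delta)V_r$, so that
\begin{equation}\label{split}
V_r=V'+V'',\qquad \|V'\|_{C^3_b}\le C_\delta,\qquad |V''|\le\mathbf 1_{\{|x|<\delta\}}.
\end{equation}

For fixed $N$, Gaussian bounds for the transition density of \eqref{sde} were proved in \cite{Os3}. Here the dependence on $N$ is essential. We combine the moving exponent with Davies' exponential weights \cite{Da}; for a related argument for \eqref{ns}, see \cite{CL}.

\begin{prop}\label{gauss}
Let $d_0=1+3\Gamma^2$. For every $N$ and every choice of the circulations in $[-\Gamma,\Gamma]$, the transition density of $X$ satisfies
\begin{equation}\label{gaussb}
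p_N(t,X,Y)\le\Big(\frac{19}{t}\Big)^N\exp\Big(-\frac{|Y-X|^2}{4d_0t}\Big),\qquad t>0,\ X,Y\in\R^{2N}.
\end{equation}
\end{prop}

\begin{proof}
Let $f$ solve $D_tf=\Delta f-b\cdot\nabla f$, where $f(0)\in C_c^\infty(\R^{2N})$ is nonnegative and not zero. Fix $a\in\R^{2N}$. For $t>0$, $h=e^{a\cdot X}f$ is a positive Schwartz function, and
$$D_th=\Delta h-(2a+b)\cdot\nabla h+(|a|^2+a\cdot b)h .$$
Fix $T>0$ and define $\theta(t)\in[0,1]$ by $t/T=3\theta^2-2\theta^3$. For $0<t<T$ set
$$p(t)=\frac1{1-\theta(t)},\qquad F=\frac{h^{p(t)}}{\int h^{p(t)}},\qquad \mathcal I=\int\frac{|\nabla F|^2}{F}.$$
Since $\dv b=0$, the transport term does not contribute to the derivative of the norm, and
$$\frac{d}{dt}\log\|h\|_{p(t)}=\theta'\int F\log F-\theta(1-\theta)\mathcal I+|a|^2+\int(a\cdot b)F .$$
Integrating by parts in $x_i$ and using \eqref{V}, we get
$$\int(a\cdot b)F\le\Gamma\sum_i|a_i|\int|\nabla_{x_i}F|\le\Gamma|a|\,\mathcal I^{1/2}\le\frac{\theta(1-\theta)}2\mathcal I+\frac{\Gamma^2|a|^2}{2\theta(1-\theta)} .$$
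The Euclidean logarithmic Sobolev inequality in $\R^{2N}$ implies $\int F\log F\le\sigma\mathcal I-N\log\sigma$ for every $\sigma>0$. We take
$$\sigma=\frac{\theta(1-\theta)}{2\theta'}=3T\theta^2(1-\theta)^2 .$$
The terms containing $\mathcal I$ cancel, and
$$\frac{d}{dt}\log\|h\|_{p(t)}\le-N\theta'\log\big(3T\theta^2(1-\theta)^2\big)+|a|^2\Big(1+\frac{\Gamma^2}{2\theta(1-\theta)}\Big).$$
Since $dt=6T\theta(1-\theta)\,d\theta$ and $h\in C([0,T];L^1\cap L^\infty)$, integration over $(0,T)$ gives
$$\|h(T)\|_\infty\le\Big(\frac{e^4}{3T}\Big)^Ne^{d_0|a|^2T}\|h(0)\|_1 .$$
Hence $p_N(T,X,Y)\le(19/T)^Ne^{d_0|a|^2T-a\cdot(Y-X)}$. The choice $a=(Y-X)/(2d_0T)$ yields \eqref{gaussb}.
\end{proof}

The right hand side of \eqref{gaussb} equals $A^N\prod_iG_{d_0t}(y_i-x_i)$, with $A=76\pi d_0$. By Chebyshev's inequality there is $L=L(\Gamma)$ such that
\begin{equation}\label{displ}
\PP\big(|X(t)-X(0)|^2>LNt\big)\le(2A)^Ne^{-LN/(8d_0)}\le e^{-N},\qquad t\ge0.
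\end{equation}

The next lemma prevents concentration of the vortices in space and time. It relies on the Feynman--Kac argument familiar from hydrodynamic limits \cite{KOV}.

\begin{lemm}\label{FK}
Let $0<s<T$. There is $C_{s,T}$ such that for every $W\in C_c((s,T)\times\R^2)$, with probability at least $1-2e^{-N}$,
\begin{equation}\label{FKb}
\int_s^T\Big(\langle\mu^N(t),W(t)\rangle+\frac1{N^2}\sum_{i\ne j}\frac1{|x_i(t)-x_j(t)|}\Big)dt\le C\|W\|_2^2+C_{s,T}.
\end{equation}
\end{lemm}

\begin{proof}
We condition on the initial data. For $n\in\N$ set
$$U_n(t,X)=\sum_iW(t,x_i)+\frac1N\sum_{i\ne j}\min\{n,|x_i-x_j|^{-1}\}.$$
Let $h$ solve $D_th=\Delta h-b\cdot\nabla h+U_nh$ for $t>s$, where $h(s)$ is the density of $X(s)$. By \eqref{gaussb}, $\|h(s)\|_2^2\le(19/s)^N$.

For $k\in H^1(\R^2)$ we have $\|k\|_4^2\le C\|k\|_2\|\nabla k\|_2$. Since $\dv(x/|x|)=1/|x|$, we also have $\int k^2|x-y|^{-1}dx\le2\|k\|_2\|\nabla k\|_2$. We apply these inequalities in each variable $x_i$ and obtain
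$$\int U_nh^2\le\|\nabla h\|_2^2+CN(1+\|W(t)\|_2^2)\|h\|_2^2 .$$
Since $\dv b=0$, the energy estimate gives $\|h(T)\|_2\le e^{CN(T+\|W\|_2^2)}\|h(s)\|_2$.

The ball $\mathcal B\subset\R^{2N}$ with center $X(0)$ and radius $\sqrt{LNT}$ has volume at most $(\pi eLT)^N$. By the Feynman--Kac formula,
$$\E\Big[\mathbf 1_{\mathcal B}(X(T))\exp\int_s^TU_n(t,X(t))\,dt\Big]=\int_{\mathcal B}h(T)\le e^{N(C\|W\|_2^2+C_{s,T})}.$$
We let $n\to\infty$, and we conclude by Chebyshev's inequality and \eqref{displ}, increasing $C_{s,T}$ by $1$.
\end{proof}

\section{Convergence for measure data}

We first work on a bounded time interval. It is important that Dirac masses are allowed in the limit, because large times will be reduced to that case by scaling. We use the Delort--Schochet symmetrization (see \cite{Sc}),
\begin{equation}\label{J}
J_r\psi(x,y)=\tfrac12(\nabla\psi(x)-\nabla\psi(y))\cdot K_r(x-y),\qquad \|J_r\psi\|_\infty\le\|D^2\psi\|_\infty .
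\end{equation}

\begin{prop}\label{finite}
Consider a sequence of systems with $N=N_n\to\infty$ vortices and radii $r_n$, along which Hypothesis \ref{base} holds. Denote their empirical vorticities by $\omega^n$. For every bounded sequence $t_n\ge0$ and every $\eps>0$, the events
$$E_n=\{\|\omega^n(t_n)-\omega(t_n)\|_*>\eps\}$$
are negligible.
\end{prop}

\begin{proof}
Suppose not. Along a subsequence, $N_n^{-1}\log\PP(E_n)\to0$ and $t_n\to t_*$. Fix $T>\sup_nt_n$. We reach a contradiction in three steps.

{\em Step 1: choice of the paths.} For $\psi\in C_c^\infty(\R^2)$, It\^o's formula gives
\begin{equation}\label{ito}
\langle\omega^n(t)-\omega^n(0),\psi\rangle=\int_0^t\big(\langle\omega^n,\Delta\psi\rangle+\langle\omega^n\otimes\omega^n,J_{r_n}\psi\rangle\big)ds+M^n_\psi(t),
\end{equation}
where $M^n_\psi$ is a continuous martingale with bracket at most $C_\psi t/N_n$. Each of the following families of events is negligible:
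\begin{enumerate}[\rm(a)]
\item $\sup_{t\le T}|M^n_\psi(t)|>1/k$, for fixed $\psi$ and $k\in\N$;
\item the failure of \eqref{FKb}, for fixed $s$ and $W$;
\item the event in \eqref{displ} at time $t_n$;
\item the event in Hypothesis \ref{base}, for fixed $\Phi$ and with threshold $1/k$.
\end{enumerate}
We take $s$ rational, and we let $\psi$, $W$, $\Phi$ run over countable dense sets of compactly supported test functions, including $W=0$. This gives a countable list of negligible families. For large $n$, any fixed finite number of them has total probability less than $\PP(E_n)$. Hence we can choose one sample path in each $E_n$, for $n$ large, so that every listed family is eventually avoided. From now on, $\omega^n$ and $\mu^n=\mu^{N_n}$ refer to these deterministic paths.

{\em Step 2: the limit equation.} By \eqref{J}, \eqref{ito} and (a), a subsequence of $\omega^n(t)$ converges vaguely, uniformly for $t\in[0,T]$. The limit $m(t)$ is vaguely continuous and has total variation at most $\Gamma$. By (d), $m(0)=\omega_0$.

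We may assume that $dt\otimes\mu^n(t)$ has a vague limit $\mu$. By (b),
$$\langle\mu,W\rangle\le C\|W\|_2^2+C_{s,T},\qquad W\in C_c((s,T)\times\R^2).$$
So $\mu$ has a density in $L^2((s,T)\times\R^2)$ for each $s>0$. The same is true of $m$, because $|m|\le\Gamma\mu$. By interpolation, $m\in L^4(s,T;L^{4/3})$.

For fixed $\delta>0$ we have $J_\delta\psi\in C_0(\R^4)$, so that $\langle\omega^n\otimes\omega^n,J_\delta\psi\rangle\to\langle m\otimes m,J_\delta\psi\rangle$ at each time. If $r_n\le\delta$, then (b) with $W=0$ gives
$$\int_s^T|\langle\omega^n\otimes\omega^n,J_{r_n}\psi-J_\delta\psi\rangle|\,dt\le C_\psi C_{s,T}\,\delta .$$
We let $n\to\infty$ and then $\delta\to0$ in \eqref{ito}, written between two positive times. Since $\|K*m\|_4\le C\|m\|_{4/3}$, the product $(K*m)m$ belongs to $L^2(s,T;L^1)$. Hence $m$ solves the equation in \eqref{ns} in the sense of distributions, and therefore in the mild sense on each interval $[s,T]$.

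{\em Step 3: identification of the limit.} For almost every $s$ we have $m(s)\in L^1\cap L^2$. Let $\widehat m$ be the solution given by Theorem \ref{known}(i) with $\widehat m(s)=m(s)$. It is bounded in $L^{4/3}$. The function $y(t)=\|m(t)-\widehat m(t)\|_{4/3}$ satisfies
$$y(t)\le C\int_s^t(t-t')^{-3/4}\beta(t')y(t')\,dt',\qquad\beta=\|m\|_{4/3}+\|\widehat m\|_{4/3}\in L^4(s,T).$$
By the Hardy--Littlewood--Sobolev inequality,
$$\|y\|_{L^4(s,s')}\le C\|\beta\|_{L^4(s,s')}\|y\|_{L^4(s,s')},\qquad s<s'\le T.$$
Arguing on consecutive short intervals we get $m=\widehat m$ on $[s,T]$. Since $s$ can be taken arbitrarily small, $m$ belongs to the uniqueness class of Theorem \ref{known}(i). So $m=\omega$.

It follows that $\omega^n(t_n)\to\omega(t_*)$ vaguely. By (c) and (d) the measures $\mu^n(t_n)$ are tight, so the convergence holds in the norm $\|\cdot\|_*$. The same is true of $\omega(t_n)\to\omega(t_*)$. This is impossible, since the paths were chosen in $E_n$.
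\end{proof}

\begin{thm}\label{thmA}
Let Hypothesis \ref{base} hold. For every $\eps>0$ there are $C,c>0$ such that
\begin{equation}\label{LD}
\PP\big(\|w^N(\tau)-w(\tau)\|_*>\eps\big)\le Ce^{-cN},\qquad\tau\ge0,\ N\in\N,\ r\in[0,1/N].
\end{equation}
\end{thm}

\begin{proof}
Otherwise there are $N_n$, $r_n$ and $\tau_n=\log(1+t_n)$ for which the probability exceeds $ne^{-N_n/n}$. In particular, $N_n\to\infty$. Since $\|w^N-w\|_*\le\|\omega^N-\omega\|_*$, Proposition \ref{finite} shows that $(t_n)$ has no bounded subsequence.

Set $\ell_n=\sqrt{1+t_n}$. The processes $\ell_n^{-1}x_i(\ell_n^2t)$ solve the vortex system with radius $r_n/\ell_n$. Their initial data satisfy Hypothesis \ref{base}, with $\rho_0$ replaced by its image under $(\gamma,x)\mapsto(\gamma,0)$. Indeed, $\Phi(\gamma,x/\ell_n)\to\Phi(\gamma,0)$ locally uniformly, and outside a negligible event only a small fraction of the points $x_i(0)$ lies outside a large disc.

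The corresponding initial vorticity is $\alpha\delta_0$, and the solution of \eqref{ns} is $\alpha G_t$. At time $s_n=t_n/(1+t_n)$, the empirical vorticity of the rescaled system is $w^{N_n}(\tau_n)$. By Proposition \ref{finite}, the events $\|w^{N_n}(\tau_n)-\alpha G_{s_n}\|_*>\eps/2$ are negligible. On the other hand, $\|\alpha G_{s_n}-w(\tau_n)\|_1\to0$ by Theorem \ref{known}(ii). This contradicts the choice of the sequence.
\end{proof}

\section{Entropy estimates and rate of convergence}

To obtain a rate we strengthen the assumptions on the data.

\begin{hyp}\label{smooth}
The pairs $(\gamma_i,x_i(0))$ are independent, with common law $\rho_0=\lambda(d\gamma)\rho_0^\gamma(x)\,dx$. The $\rho_0^\gamma$ are positive $C^2$ probability densities, and there is $M>0$ such that, for every $\gamma$ and $x$,
$$\rho_0^\gamma(x)\le Me^{-|x|^2/M},\qquad|\nabla\log\rho_0^\gamma(x)|^2+\frac{|D^2\rho_0^\gamma(x)|}{\rho_0^\gamma(x)}\le M(1+|x|^2).$$
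\end{hyp}

Hypothesis \ref{smooth} is in force for the rest of the paper. A dilation $(t,x)\mapsto(t/\ell^2,x/\ell)$ with $\ell\ge1$ preserves the equations and the relative entropies, decreases $r$, and changes $\xi$ by a factor bounded above and below. So we may assume that $\rho_0^\gamma\le Ce^{-|x|^2}$.

In the variables \eqref{ssv} the vortices solve
$$d\xi_i=\Big((K_r*w^N)(\xi_i)-\frac{\xi_i}2\Big)d\tau+\sqrt2\,d\widetilde B_i ,$$
with new independent Brownian motions $\widetilde B_i$. Here and below $r$ stands for the rescaled radius $re^{-\tau/2}\le1/N$. Let $\rho^\gamma_\tau$ solve $D_\tau\rho=\A(\tau)^*\rho$ with initial datum $\rho_0^\gamma$. For each $\gamma$, this is an evolution system of measures for the diffusion generated by \eqref{oper}. We set
$$\rho_\tau=\lambda(d\gamma)\rho_\tau^\gamma(\xi)\,d\xi,\qquad z_i=(\gamma_i,\xi_i),\qquad\nu=w^N-w .$$
By uniqueness for the linear equation, $w(\tau)=\int\gamma\rho^\gamma_\tau\,\lambda(d\gamma)$.

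Let $F_\tau$ be the density of the law of $(z_1(\tau),\dots,z_N(\tau))$ with respect to $\rho_\tau^{\otimes N}$. The relative entropy and the relative Fisher information are
$$H(\tau)=\int F_\tau\log F_\tau\,d\rho_\tau^{\otimes N},\qquad I(\tau)=\sum_{i=1}^N\int\frac{|\nabla_{\xi_i}F_\tau|^2}{F_\tau}\,d\rho_\tau^{\otimes N}.$$
They are not divided by $N$. We have $H(0)=0$. For fixed $N$ and $r>0$, the quantity $H^*(\tau)=\sup_{s\le\tau}H(s)$ is finite by Girsanov's theorem.

\subsection{Linear estimates}
The next two propositions are proved in the Appendix.

\begin{prop}\label{limit}
For every $\gamma$ and $\tau\ge0$ we have
\begin{equation}\label{logder}
\rho_\tau^\gamma\le CG,\qquad|\nabla\log\rho_\tau^\gamma|^2+\frac{|D^2\rho_\tau^\gamma|}{\rho_\tau^\gamma}\le Cq .
\end{equation}
Moreover, there are $T_0,C_0>0$ such that, for every $\gamma$ and $\tau\ge T_0$,
\begin{equation}\label{LSI}
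\int F\log F\,\rho_\tau^\gamma\,d\xi\le C_0\int\frac{|\nabla F|^2}F\,\rho_\tau^\gamma\,d\xi
\end{equation}
whenever $F\in C^1(\R^2)$ is positive and $\int F\rho_\tau^\gamma\,d\xi=1$.
\end{prop}

The second proposition concerns the adjoint of the linearized vorticity equation.

\begin{prop}\label{dual}
For $\tau\ge0$ and $\|\psi\|_{C^3_b}\le1$, the problem
\begin{equation}\label{dualeq}
\left\{\begin{array}{l}
\displaystyle D_s\varphi+\Delta\varphi-\frac\xi2\cdot\nabla\varphi+2\int J_0\varphi(\xi,\eta)\,w(s,\eta)\,d\eta=0,\qquad0\le s<\tau,\\[2mm]
\varphi(\tau)=\psi,
\end{array}\right.
\end{equation}
has a classical solution such that $\|\varphi(s)\|_\infty\le C$ and $\|\nabla\varphi(s)\|_{C^1_b}\le Ce^{-(\tau-s)/4}$.
\end{prop}

\subsection{Concentration estimates}
We use the entropy inequality: if $P$ has relative entropy $H$ with respect to $Q$, then
\begin{equation}\label{DV}
\int\Phi\,dP\le\frac1\kappa\Big(H+\log\int e^{\kappa\Phi}dQ\Big),\qquad\kappa>0 .
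\end{equation}
To decouple double sums we use the standard random splitting of the indices (see \cite{Ve}). Let $e_1,\dots,e_N$ be independent, uniformly distributed in $\{0,1\}$, and independent of the vortices. We write $\E_e$ for the average over them.

Part (ii) of the next lemma is a form of the large deviation estimate of \cite{JW}. We include the short proof.

\begin{lemm}\label{fluct}
Let $\Pi=N^{-1}\sum_i\delta_{z_i(\tau)}-\rho_\tau$.
\begin{enumerate}[\rm(i)]
\item If $\int e^{\Phi^2/\sigma^2}d\rho_\tau\le2$, then $N\,\E\langle\Pi,\Phi\rangle^2\le C\sigma^2(1+H(\tau))$.
\item If $\Phi$ is bounded and measurable on $S\times S$, then
$$N\,\E|\langle\Pi\otimes\Pi,\Phi\rangle|\le C\|\Phi\|_\infty(1+H(\tau)).$$
\end{enumerate}
\end{lemm}

\begin{proof}
By \eqref{DV}, it is enough to bound exponential moments when the $z_i$ are independent with law $\rho_\tau$. In case (i), the bound $\E\exp(cN\langle\Pi,\Phi\rangle^2/\sigma^2)\le2$ is Hoeffding's inequality for subgaussian variables \cite{Ve}.

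In case (ii) we may assume that $\Phi$ has zero mean in each variable, and that $\|\Phi\|_\infty$ is a small absolute constant. Then $N\langle\Pi\otimes\Pi,\Phi\rangle=N^{-1}\sum_{i,j}\Phi(z_i,z_j)$, and the diagonal part is bounded. The rest equals
$$\E_e\sum_{i:\,e_i=0}Y(z_i),\qquad Y=\frac4N\sum_je_j\Phi(\cdot,z_j).$$
Since $|Y|\le1$ and $\int Yd\rho_\tau=0$, we have $\int e^Yd\rho_\tau\le\exp\int Y^2d\rho_\tau$. We use Jensen's inequality and integrate first in the variables with $e_i=0$. The exponential moment of the off-diagonal part is then at most
$$\E\exp\Big(N\int Y^2d\rho_\tau\Big)\le\int\E\,e^{NY(z)^2}\rho_\tau(dz)\le2,$$
again by Hoeffding's inequality. The same bound holds for $-\Phi$.
\end{proof}

Now we introduce the random matrix fields
$$\zeta_j=\gamma_jV_r(\cdot-\xi_j)-V_r*w,\qquad Z=\frac1N\sum_j\zeta_j=V_r*\nu,\qquad\widetilde Z=\frac2N\sum_je_j\zeta_j .$$
They satisfy $|\zeta_j|\le2\Gamma$, $|Z|\le2\Gamma$ and $|\widetilde Z|\le4\Gamma$.

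\begin{lemm}\label{good}
We have $\E\big(N^{-1}\sum_iq(\xi_i)\big)^2\le C$. For every $\eps>0$ the events $\|\widetilde Z\|_\infty>\eps$ are negligible, uniformly with respect to $\tau\ge0$.
\end{lemm}

\begin{proof}
We use $\rho_0^\gamma\le CG$ and \eqref{gaussb}. Given the circulations, the density of $X(t)$ is at most $C^NG_{1+d_0t}^{\otimes N}$. So the density of $(\xi_1,\dots,\xi_N)$ is at most $C^NG_{d_0}^{\otimes N}$. It follows that
\begin{equation}\label{tail}
\PP\Big(\frac1N\sum_iq(\xi_i)>R\Big)\le C^Ne^{-cRN},\qquad R>0,
\end{equation}
which gives the first statement. It also follows that, for $\vartheta\in(0,1)$, the probability that some disc of radius $\delta$ contains at least $\vartheta N$ vortices is at most $C^N\delta^{2(\vartheta N-1)}$. For $\delta$ small, depending on $\vartheta$, this event is negligible.

Write $\widetilde Z=V_r*(\nu+\nu')$, where $\nu'=N^{-1}\sum_j(2e_j-1)(\gamma_j\delta_{\xi_j}-w)$. Outside the last event, \eqref{split} gives
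$$\|\widetilde Z\|_\infty\le2\Gamma\vartheta+C\delta^2+C_\delta(\|\nu\|_*+\|\nu'\|_*).$$
We fix $\vartheta$ and $\delta$ so that the first two terms add up to less than $\eps/2$. By Theorem \ref{thmA}, $\|\nu\|_*$ is as small as we wish outside a negligible event.

The same is true of $\|\nu'\|_*$. Indeed, the mass of $|\nu'|$ outside a large disc is controlled by \eqref{tail} and by $|w|\le CG$. On that disc, the unit ball of $C^1_b$ has a finite net for the uniform norm. For each element $\psi$ of the net we apply Hoeffding's inequality to $\langle\nu',\psi\rangle$, conditionally on the vortices.
\end{proof}

\subsection{The uniform bound}
First we bound the entropy in terms of the mean square fluctuation
$$\Lambda(\tau)=\sup_{\xi\in\R^2}N\,\E|Z(\tau,\xi)|^2 .$$

\begin{prop}\label{entropy}
For every $\tau\ge0$ we have
\begin{equation}\label{HL}
H^*(\tau)\le C_1\Big(1+\sup_{s\le\tau}\Lambda(s)\Big),
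\end{equation}
with $C_1$ independent of $N$, $r$ and $\tau$.
\end{prop}

\begin{proof}
{\em Step 1: the derivative of $H$.} For fixed $N$ and $r>0$, on bounded time intervals, the densities and their first two space derivatives have Gaussian decay, and their logarithms grow at most quadratically. This justifies the following computations. Since the reference measure solves the adjoint equation of \eqref{oper} in each variable, the drift $v-\xi/2$ cancels:
$$H'=-I+\sum_i\E\big[(K_r*w^N-v)(\xi_i)\cdot\nabla_{\xi_i}\log F_\tau\big].$$
We have $K_r*w^N-v=\dv Z+(K_r-K)*w$. The last field is bounded by $Cr\le C/N$, so it contributes at most $I/4+C$.

The field $\dv Z$ is divergence free. Moreover, $V_r$ vanishes near $0$, so that the $i$-th vortex does not act on itself. Two integrations by parts in $\xi_i$ give
$$\E\big[\dv Z(\xi_i)\cdot\nabla_{\xi_i}\log F_\tau\big]=\E\Big[Z(\xi_i):\big(\nabla\log\rho_\tau^{\gamma_i}(\xi_i)\otimes\nabla_{\xi_i}\log F_\tau+\Theta(z_i)\big)\Big],$$
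where $\Theta(\gamma,\xi)=D^2\rho^\gamma_\tau(\xi)/\rho_\tau^\gamma(\xi)$. By \eqref{logder} and Young's inequality,
\begin{equation}\label{H1}
H'\le-\frac I2+C+\sum_i\E\big[C_2\,q(\xi_i)|Z(\xi_i)|^2+Z(\xi_i):\Theta(z_i)\big].
\end{equation}

{\em Step 2: decoupling.} For $z=(\gamma,\xi)$ set
$$\Psi(z)=2C_2\,q(\xi)|\widetilde Z(\xi)|^2+\widetilde Z(\xi):\Theta(z).$$
The average of $\widetilde Z$ over the $e_j$, given $e_i=0$, is $Z-\zeta_i/N$. By convexity, the $i$-th bracket in \eqref{H1} is at most $2\E_e[(1-e_i)\Psi(z_i)]+Cq(\xi_i)/N$. Hence Lemma \ref{good} gives
\begin{equation}\label{H2}
H'\le-\frac I2+C+2\,\E\sum_{i:\,e_i=0}\Psi(z_i).
\end{equation}
By \eqref{logder}, $|\Psi|\le C_3q|\widetilde Z|$. Moreover, $\int\widetilde Z:\Theta\,d\rho_\tau=0$, because $\dv\dv\widetilde Z=0$.

Set $\kappa=8C_0$ and $E=\{\|\widetilde Z\|_\infty\le(8\kappa C_3)^{-1}\}$. By Lemma \ref{good} and the Cauchy--Schwarz inequality, the complement of $E$ contributes at most $CN\,\PP(E^c)^{1/2}\le C$ to \eqref{H2}. On $E$ we have $\kappa|\Psi|\le q/8$. Using $1+y\le e^y\le1+y+y^2e^{|y|}$ and $\rho^\gamma_\tau\le CG$, we get
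\begin{equation}\label{expm}
0\le\int e^{\kappa\Psi}d\rho_\tau-1\le C\int|\widetilde Z|^2q^2e^{q/8}G\,d\xi\qquad\text{on }E .
\end{equation}
The weight $q^2e^{q/8}G$ is integrable.

Now we condition on $(e_j)$ and on the $z_j$ with $e_j=1$. This fixes $\Psi$ and $E$. By the chain rule, the relative entropy of the conditional law of the other vortices, with respect to the product of copies of $\rho_\tau$, has mean at most $H$. So \eqref{DV} and \eqref{expm} give
$$\E\Big[\mathbf 1_E\sum_{i:\,e_i=0}\Psi(z_i)\Big]\le\frac H\kappa+CN\sup_\xi\E|\widetilde Z(\xi)|^2\le\frac H\kappa+C(1+\Lambda).$$
In the last step we used $\E_e|\widetilde Z|^2\le|Z|^2+4\Gamma^2/N$.

{\em Step 3: conclusion.} We have shown that
$$H'\le-\frac I2+\frac H{4C_0}+C(1+\Lambda).$$
For $\tau\ge T_0$ we tensorize \eqref{LSI}, conditionally on the circulations, and we get $H\le C_0I$. Hence $H'\le-H/(4C_0)+C(1+\Lambda)$ on $[T_0,+\infty)$. Gronwall's lemma, applied on $[0,T_0]$ and on $[T_0,+\infty)$, yields \eqref{HL}.
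\end{proof}

Lemma \ref{fluct}(i) alone gives $\Lambda\le C(1+H)$, which is not enough, since $C_1$ is not small. In the next proof we show that the factor in front of the entropy can be made arbitrarily small.

\begin{thm}\label{thmB}
Let Hypothesis \ref{smooth} hold. There is $C>0$ such that, for every $N\in\N$, $r\in[0,1/N]$ and $\tau\ge0$,
\begin{equation}\label{main}
H(\tau)\le C .
\end{equation}
Moreover,
\begin{align}
\E\langle w^N(\tau)-w(\tau),\psi\rangle^2&\le\frac CN\|\psi\|_\infty^2,&&\psi\in C_b(\R^2),\label{strong}\\
\big|\E\langle w^N(\tau)-w(\tau),\psi\rangle\big|&\le\frac CN\|\psi\|_{C^3_b},&&\psi\in C^3_b(\R^2).\label{weak}
\end{align}
\end{thm}

\begin{proof}
{\em Step 1: smooth observables.} Let $\|\psi\|_{C^3_b}\le1$, let $\varphi$ solve \eqref{dualeq}, and set $Y=\langle\nu(\tau),\psi\rangle$. We apply It\^o's formula to $\langle w^N(s),\varphi(s)\rangle$ and subtract the equation for $\langle w(s),\varphi(s)\rangle$. The interaction terms give
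$$\langle w^N\otimes w^N,J_r\varphi\rangle-\langle w\otimes w,J_0\varphi\rangle=2\langle\nu\otimes w,J_0\varphi\rangle+\langle\nu\otimes\nu,J_r\varphi\rangle+\mathcal R .$$
Here $|\mathcal R|\le Cr^2\|D^2\varphi\|_\infty$, because $w$ is bounded. The terms that are linear in $\nu$ cancel by \eqref{dualeq}. So $Y=Y_1+Y_2$, where
\begin{align*}
Y_1&=\langle\nu(0),\varphi(0)\rangle+\frac{\sqrt2}N\sum_i\gamma_i\int_0^\tau\nabla\varphi(s,\xi_i)\cdot d\widetilde B_i,\\
Y_2&=\int_0^\tau\big(\langle\nu\otimes\nu,J_r\varphi\rangle+\mathcal R\big)ds .
\end{align*}
We use the independence of the initial data, Proposition \ref{dual}, \eqref{J}, and Lemma \ref{fluct}(ii) with $\Phi=\gamma\gamma'J_r\varphi(\xi,\xi')$. They give
\begin{equation}\label{Y12}
\E Y_1=0,\qquad\E Y_1^2\le\frac CN,\qquad|Y_2|\le C,\qquad\E|Y_2|\le\frac{C(1+H^*(\tau))}N .
\end{equation}
Since $Y_1^2=(Y-Y_2)^2\ge Y^2-2YY_2$, we have $Y^2\le Y_1^2+2|Y||Y_2|$. Moreover $|Y|\le2\Gamma$, and for each $\eps>0$ the events $|Y|>\eps$ are negligible by Theorem \ref{thmA}, uniformly in $\tau$ and $\psi$. Therefore
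\begin{equation}\label{small}
N\,\E\langle\nu(\tau),\psi\rangle^2\le C_\eps+C\eps H^*(\tau),\qquad\|\psi\|_{C_b^3}\le1,
\end{equation}
where $C$ does not depend on $\eps$.

{\em Step 2: closing the estimate.} By \eqref{split}, $Z(\xi)=\langle\nu,V'(\xi-\cdot)\rangle+\langle\nu,V''(\xi-\cdot)\rangle$. We apply \eqref{small} to the entries of the first term.

Let $\Phi(\gamma,\eta)$ be an entry of $\gamma V''(\xi-\eta)$, and let $\sigma^2=\Gamma^2/\log(1/\delta)$. The densities $\rho^\gamma_\tau$ are uniformly bounded, so that
$$\int e^{\Phi^2/\sigma^2}d\rho_\tau\le1+C\delta^2e^{\Gamma^2/\sigma^2}=1+C\delta\le2$$
for small $\delta$. Hence Lemma \ref{fluct}(i) applies to the second term. We obtain
$$\Lambda(\tau)\le C_{\delta,\eps}+\Big(\frac C{\log(1/\delta)}+C_\delta\,\eps\Big)H^*(\tau).$$
We choose first $\delta$ and then $\eps$, so that the coefficient of $H^*(\tau)$ is at most $1/(2C_1)$. Since $H^*$ is finite and nondecreasing, \eqref{HL} yields \eqref{main}. Then \eqref{strong} follows from Lemma \ref{fluct}(i), and \eqref{weak} follows from \eqref{Y12}.
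\end{proof}

\begin{rmk}
By \eqref{main}, the superadditivity of relative entropy and Pinsker's inequality, the joint law of any $k$ vortices is at total variation distance at most $C\sqrt{k/N}$ from $\rho_\tau^{\otimes k}$, for all times. This statement and \eqref{main} read the same in the original variables. The order $1/N$ in \eqref{strong} cannot be improved, as the case $\tau=0$ shows.
\end{rmk}

\begin{rmk}\label{examples}
Theorem \ref{thmB} applies to every $\omega_0\in C^2(\R^2)$ whose derivatives up to order two have Gaussian decay, whatever its sign and size. Choose $a$ and $\Gamma$ so large that $|D^k\omega_0|\le\Gamma G_a/2$ for $k\le2$, and set
$$\rho_0(\{\pm\Gamma\}\times dx)=\tfrac12\big(G_a(x)\pm\Gamma^{-1}\omega_0(x)\big)dx .$$
This law satisfies Hypothesis \ref{smooth}, and its vorticity is $\omega_0$.
\end{rmk}

\appendix
\section{Linear parabolic equations along the limit flow}

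Let $P_t$ be the Ornstein--Uhlenbeck semigroup generated by $\Delta-\frac\xi2\cdot\nabla$. By Mehler's formula, $\nabla P_t=e^{-t/2}P_t\nabla$, $P_t$ is a contraction in each space $C_b^k$, and
\begin{equation}\label{OU}
\|P_th\|_{C^k_b}\le C_k(1+t^{-k/2})\|h\|_\infty,\qquad t>0 .
\end{equation}
Set $\widetilde w=w-\alpha G$. We have $\xi\cdot(K*G)=0$, $\xi\cdot K(\xi-\eta)=\eta\cdot K(\xi-\eta)$, and $\|\,|K|*|h|\,\|_\infty\le C(\|h\|_1+\|h\|_4)$. Since $w$ is bounded, Theorem \ref{known}(ii) gives
\begin{equation}\label{decay}
\|\widetilde w\|_2+\|K*\widetilde w\|_\infty+\|\xi\cdot v\|_\infty\le Ce^{-c\tau}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{limit}]
Set $g=\rho_\tau^\gamma/G$. No constant below depends on $\gamma$.

{\em Step 1: Gaussian bounds.} The upper bound on $\rho_0^\gamma$ and its unit mass give a point of a fixed disc where $\rho_0^\gamma\ge c$. The bound on $\nabla\log\rho_0^\gamma$ then gives $cG_{a_0}\le\rho_0^\gamma\le CG$ for some $a_0\in(0,1)$. In the original variables,
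$$(D_t+u\cdot\nabla-\Delta)G_{t+a}=-\frac{x\cdot u}{2(t+a)}G_{t+a},\qquad a>0 .$$
Since $x\cdot u=\xi\cdot v$, the sup norm of the last coefficient is integrable on $(0,+\infty)$, by \eqref{decay}. By comparison, the solution with datum $\rho_0^\gamma$ lies between $cG_{t+a_0}$ and $CG_{t+1}$. Hence
\begin{equation}\label{g0}
c\exp(-Ce^{-\tau}|\xi|^2)\le g\le C .
\end{equation}

{\em Step 2: bounded derivatives.} With $U=\xi\cdot v/2$, we have
$$\mathcal Hg:=D_\tau g-\Delta g+\Big(\frac\xi2+v\Big)\cdot\nabla g-Ug=0,\qquad g(0)\in C^2_b .$$
The functions $v$ and $U$ are bounded. On intervals of length one we use the variation of constants formula for $P_t$, estimate \eqref{OU} with $k=1$, and the singular Gronwall lemma. Together with \eqref{g0}, they give $\|\nabla g\|_\infty\le C$.

So $|\nabla w|\le CqG$, and $v$, $U$ are bounded in $C^1_b$. The same argument for the differentiated equation gives $\|D^2g\|_\infty\le C$. Therefore
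\begin{equation}\label{wv}
|D^kw|\le CqG,\qquad|D^kv|\le Cq^{-1/2},\qquad|D^kU|\le C,\qquad k\le2 .
\end{equation}

{\em Step 3: logarithmic derivatives.} We use Hamilton's maximum principle argument \cite{Ha}, which was applied to vortex flows in \cite{FW1}. Set
$$Q_1=\frac{|\nabla g|^2}g,\qquad Q=Q_1+|D^2g|,\qquad Y=|D^2\log g| .$$
Then $Q\le2Q_1+gY$. Moreover $Q$ is bounded, because $g>0$ implies $Q_1\le2\|D^2g\|_\infty$. Differentiating the equation and using \eqref{wv} and Kato's inequality, we get
$$\mathcal HQ_1\le-2gY^2+C(Q_1+g),\qquad\mathcal H|D^2g|\le C(gY+Q_1+g).$$
We work on an interval $[s,s+1]$. Let $\phi(\tau)=\tau-s$ if $s>0$, and $\phi\equiv1$ if $s=0$. Then
$$\mathcal H(\phi^2Q)\le-2\phi^2gY^2+C\phi(gY+Q_1+g)\le C(Q_1+g).$$
On the other hand, let $g_*=e\sup g$ and $\Phi=g\log(g_*/g)+(1+\sup|U|)(\tau-s)g$. A direct computation gives $\mathcal H\Phi\ge Q_1+g$.

At time $s$ we have $\phi^2Q\le C\Phi$. This is clear if $s>0$. If $s=0$, it follows from $Q(0)\le Cqg(0)$ and $g(0)\le Ce^{-3|\xi|^2/4}$. The maximum principle holds for bounded subsolutions, since $q$ is a Lyapunov function. Hence $\phi^2Q\le C\Phi$ on $[s,s+1]$. Taking $s=\max\{\tau-1,0\}$ and recalling \eqref{g0}, we obtain
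\begin{equation}\label{g2}
|\log g|+|\nabla\log g|^2+\frac{|D^2g|}g\le C(1+e^{-\tau}|\xi|^2).
\end{equation}
Estimates \eqref{g0} and \eqref{g2} imply \eqref{logder}.

{\em Step 4: the logarithmic Sobolev inequality.} We follow the perturbation method of \cite{AS}. Write $d\rho=gG\,d\xi$. Let $h\in C^1_b$ satisfy $\int h^2d\rho=1$, and set $k=h\sqrt g$. For the Gaussian measure,
$$\int|\xi|^2k^2G+\int k^2\log(k^2)\,G\le C\Big(1+\int|\nabla k|^2G\Big),$$
and both terms on the left are nonnegative. By \eqref{g2},
$$\int|\nabla k|^2G+\int h^2|\log g|\,d\rho\le2\int|\nabla h|^2d\rho+C+Ce^{-\tau}\int|\xi|^2h^2d\rho .$$
For $\tau\ge T_0$, with $T_0$ large, the last term can be absorbed. We get
\begin{equation}\label{defective}
\int|\xi|^2h^2d\rho+\int h^2\log(h^2)\,d\rho\le C_4\Big(1+\int|\nabla h|^2d\rho\Big).
\end{equation}
Let $B$ be the disc with center $0$ and radius $\sqrt{2C_4}$. By homogeneity, \eqref{defective} gives $\int_{B^c}h^2d\rho\le\frac12\int(h^2+|\nabla h|^2)d\rho$ for every $h\in C^1_b$. On $B$ the density of $\rho$ is bounded above and below, so a Poincar\'e inequality holds there. Subtracting from $h$ its mean over $B$, we obtain a Poincar\'e inequality for $\rho$ with a uniform constant. By Rothaus' lemma (see \cite[Sect. 5.1]{BGL}), this inequality and \eqref{defective} imply \eqref{LSI}.
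\end{proof}

\begin{proof}[Proof of Proposition \ref{dual}]
The integral term in \eqref{dualeq} is
$$\mathcal S_w\varphi(\xi)=(K*w)(\xi)\cdot\nabla\varphi(\xi)+\int K(\eta-\xi)\cdot\nabla\varphi(\eta)\,w(\eta)\,d\eta .$$
By \eqref{wv},
\begin{equation}\label{Sw}
\|\mathcal S_w\varphi\|_{C^1_b}\le C[\varphi],\qquad[\varphi]:=\sup_{\R^2}\,q^{-1/2}(|\nabla\varphi|+|D^2\varphi|).
\end{equation}
By \eqref{OU}, the variation of constants formula has a unique solution that is bounded in $C^{5/2}_b$ on $[0,\tau]$. It is classical by interior regularity. It remains to prove the uniform bounds.

{\em Step 1: decay in $L^2(G\,d\xi)$.} Let $\|\cdot\|_G$ be the norm of this space. Set $\varphi_0=\varphi-\int\varphi G$, $y=\|\varphi_0\|_G$ and $h=\varphi_0G$. We have $\dv(G\,K*G)=0$ and $(\xi-\eta)\cdot K(\xi-\eta)=0$. Hence
$$\int\varphi_0\,(\mathcal S_G\varphi)\,G=\int(K*h)\cdot\nabla\varphi\,G=\frac12\int h\,\xi\cdot(K*h)=0 .$$
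This is the skew-symmetry found in \cite{GW}. Moreover,
$$\|\mathcal S_{\widetilde w}\varphi\|_G\le\|K*\widetilde w\|_\infty\|\nabla\varphi\|_G+C\|\widetilde w\nabla\varphi\|_{4/3}\le\beta(s)\|\nabla\varphi\|_G,$$
where $\beta=\|K*\widetilde w\|_\infty+C\|\widetilde wG^{-1/2}\|_4$. Since $|\widetilde w|\le CG$, we have $\|\widetilde wG^{-1/2}\|_4^4\le C\|\widetilde w\|_2^2$. So $\beta$ decays exponentially, by \eqref{decay}. The Gaussian Poincar\'e inequality $y^2\le2\|\nabla\varphi\|_G^2$ now gives
$$-\frac{d}{ds}y^2\le-2\|\nabla\varphi\|_G^2+2\beta y\|\nabla\varphi\|_G\le\Big(\beta^2-\frac12\Big)y^2 .$$
Therefore $y(s)\le Ce^{-(\tau-s)/4}$.

{\em Step 2: decay of the derivatives.} Set $n(s)=\|\nabla\varphi(s)\|_{C_b^{3/2}}$. By \eqref{OU} and \eqref{Sw},
$$n(s)\le Ce^{-(\tau-s)/2}+C\int_s^\tau e^{-(s'-s)/2}\big(1+(s'-s)^{-3/4}\big)[\varphi(s')]\,ds' .$$
For every $\eps>0$ there is $C_\eps$ such that $[\varphi]\le\eps n+C_\eps y$ for all $\varphi\in C^{5/2}_b$. Otherwise there would be a sequence with $[\varphi]=1$, $n\le1/\eps$ and $y\to0$. By the Arzel\`a--Ascoli theorem its gradients would tend to $0$ in $C^1_{\rm loc}$. Since $q^{-1/2}$ vanishes at infinity, this would force $[\varphi]\to0$.

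We insert this inequality with $\eps$ small, multiply by $e^{(\tau-s)/4}$, and take the supremum over $s\in[0,\tau]$. By Step 1 we get $n(s)\le Ce^{-(\tau-s)/4}$. Finally, \eqref{Sw} gives $\|\varphi(s)\|_\infty\le1+C\int_s^\tau n(s')\,ds'\le C$.
\end{proof}

\end{document}
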